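\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage[letterpaper,total={6in,8.5in}]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{IntroA}{Corollary~\ref{cor:total}}
\newtheorem*{IntroB}{Theorem~\ref{thm:hilbert}}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Liouville Volume of Hitchin Representations]{Fuchsian Representations Minimise the Total Liouville Volume on Hitchin Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, among the Hitchin representations of a closed surface group into $\PSL(n,\R)$, the self-intersection of the total Liouville current is minimised exactly by the Fuchsian ones, for every $n$. For $n\leqslant 9$ we prove the same for the Liouville volume of Bridgeman, Canary, Labourie and Sambarino. Both statements were known for $n=3$. Transport equations for the Frenet frame reduce the problem to a question about entropies. An energy identity, which is a matrix counterpart of Pestov's identity, then shows that the sum of these entropies depends only on $n$ and the Euler characteristic.
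\end{abstract}

\maketitle

\section{Introduction}

A \textit{geodesic current} on a closed oriented surface $S$ of negative Euler characteristic is a Radon measure on the space of oriented geodesics of the universal cover which is invariant under $\Gamma=\pi_1(S)$. Closed curves define currents, and Bonahon~\cite{Bon} extended their geometric intersection number to a continuous symmetric bilinear form $i$. A hyperbolic metric has a \textit{Liouville current} $\nu_0$, whose intersection with a closed curve is the length of its geodesic representative. The self-intersection of $\nu_0$ is $\pi/2$ times the area, so that
\begin{equation}\label{eq:bonahon}
i(\nu_0,\nu_0)=\pi^2|\chi(S)|.
\end{equation}

A representation $\rho:\Gamma\to\PSL(n,\R)$ is \textit{Fuchsian} if it is the holonomy of a hyperbolic metric followed by the irreducible representation of $\PSL(2,\R)$. It is a \textit{Hitchin representation} if it can be deformed into a Fuchsian one~\cite{Hit}. In that case Labourie~\cite{Lab1} proved that for $\gamma\neq1$ the logarithms of the moduli of the eigenvalues of $\rho(\gamma)$ are distinct. We denote them by $\lambda_1(\gamma)>\dots>\lambda_n(\gamma)$ and set
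$$
\alpha_k=\lambda_k-\lambda_{k+1},\qquad L_k=\sum_{j=1}^k(\lambda_j-\lambda_{n+1-j}),\qquad 1\leqslant k\leqslant n-1.
$$
By work of Labourie~\cite{Lab2} for $k=1$ and of Martone and Zhang~\cite{MZ} in general, there are Liouville currents $\mu_1,\dots,\mu_{n-1}$ with $i(\mu_k,\gamma)=L_k(\gamma)$.

Two currents stand out. The first is $\mu_1$, which computes the Hilbert length $\lambda_1-\lambda_n$. Its self-intersection is the \textit{Liouville volume} of $\rho$, introduced by Bridgeman, Canary, Labourie and Sambarino~\cite{BCLS}. The second is the \textit{total Liouville current}
$$
\mu=\mu_1+\dots+\mu_{n-1}.
$$
It computes $\sum_{j<l}(\lambda_j-\lambda_l)$, the logarithm of the Jacobian of $\rho(\gamma)$ at its repelling flag. We call $i(\mu,\mu)$ the \textit{total Liouville volume}. In contrast with~\eqref{eq:bonahon}, these volumes vary with $\rho$ when $n\geqslant3$, and one would like to know whether they are smallest at the Fuchsian representations.

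For $n=3$ the two volumes are proportional and the answer is known. Hitchin representations are then the holonomies of properly convex projective structures. Using affine spheres, Tholozan~\cite{Tho} showed that their Hilbert length spectrum dominates that of a Fuchsian representation. From this it is deduced in~\cite{BCLS} that $i(\mu_1,\mu_1)\geqslant4\pi^2|\chi(S)|$, with equality only in the Fuchsian case. Other area estimates for $n=3$ can be found in~\cite{AC,FM}, and a similar domination holds for representations into $\mathrm{SO}(2,3)$~\cite{CTT}. However, domination fails in general once $n\geqslant4$, see~\cite{LZ,Tho}. As far as we know, the minimum of either volume has not been determined for any $n\geqslant4$.

Here we solve this problem for the total Liouville volume.

\begin{IntroA}
For every $n\geqslant3$ and every Hitchin representation $\rho:\Gamma\to\PSL(n,\R)$,
$$
i(\mu,\mu)\geqslant\left(\frac{n^3-n}{6}\right)^2\pi^2|\chi(S)|,
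$$
with equality if and only if $\rho$ is Fuchsian.
\end{IntroA}

For the Liouville volume of~\cite{BCLS} we obtain the sharp result in the next six dimensions.

\begin{IntroB}
For $3\leqslant n\leqslant9$ and every Hitchin representation $\rho:\Gamma\to\PSL(n,\R)$,
$$
i(\mu_1,\mu_1)\geqslant(n-1)^2\pi^2|\chi(S)|,
$$
with equality if and only if $\rho$ is Fuchsian.
\end{IntroB}

For $n\geqslant10$ we do not prove this last inequality. We show in Appendix~\ref{app} that it holds after multiplying the right hand side by $4/5$.

Our strategy resembles that of Mettler and Paternain~\cite{MP}. They treat a rigidity problem for convex projective surfaces by comparing volume forms to get a transport equation on the unit tangent bundle, and then integrating an energy identity of Pestov type. For $n\geqslant4$ we have no affine sphere and hence no smooth thermostat at our disposal. Instead we work with the Frenet frame of $\rho$, which is Lipschitz for a suitable structure on the unit tangent bundle. Its derivative is a tridiagonal flat connection $A$. The off-diagonal entries of $A$ solve transport equations, and these imply that the average of any simple root $\alpha_j$ with respect to $\mu_k$ is at least the entropy $h(\mu_k)$ (Proposition~\ref{prop:entropy}).

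Pestov's identity expresses the invariance of an integral of the form $\int\eta\wedge d\eta$. Its role is played here by the invariance of the Chern--Simons integral $\int\tr(A\wedge dA)$, which gives (Proposition~\ref{prop:energy})
\begin{equation}\label{eq:sumrule}
h(\mu_1)+\dots+h(\mu_{n-1})=\frac{n^3-n}{6}\,\pi^2|\chi(S)|.
\end{equation}
For $n=2$ this is~\eqref{eq:bonahon}. Thus Bonahon's formula does survive in higher rank, provided it is read as a statement about entropy rather than area.

\section{Preliminaries}

This section fixes notation and records the results on Anosov flows and Hitchin representations on which we rely.

\subsection{The space of triples}

An auxiliary hyperbolic metric makes $\Gamma$ a lattice in $\PSL(2,\R)$, with oriented boundary $\partial\Gamma=\mathbb{RP}^1$. An oriented geodesic is a pair $(x,y)$ of distinct points of $\partial\Gamma$, where $x$ is the forward endpoint. Let $\T$ be the space of positively ordered triples $v=(x,y,z)$. Each triple is $g(\infty,0,1)$ for a unique $g\in\PSL(2,\R)$, so $U=\Gamma\backslash\T$ is the unit tangent bundle of $S$. The geodesic flow is $\phi_tv=g(\infty,0,e^t)$. For $0<\varepsilon<1$ we set
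$$
I_\varepsilon(v)=g\{|w|\geqslant1/\varepsilon\},\qquad J_\varepsilon(v)=g\{|w|\leqslant\varepsilon\}.
$$
These are intervals around $x$ and $y$, and $I_\varepsilon(\phi_Tv)\subset I_\varepsilon(v)$ for $T\geqslant0$.

\subsection{Currents and equilibrium states}

A current $\nu$ corresponds to the finite flow invariant measure $\hat\nu=\nu\otimes dt$ on $U$. The multiples of closed orbits are dense among currents~\cite{Sig}. The form $i$ ignores orientations: $i(\nu,\gamma)$ is the $\nu$-measure of a fundamental domain for $\langle\gamma\rangle$ in the set of all oriented geodesics crossing the axis of $\gamma$. For $\nu\neq0$ we define
$$
h(\nu)=\hat\nu(U)\cdot\bigl(\text{metric entropy of }\hat\nu/\hat\nu(U)\bigr)\geqslant0.
$$

We use the following standard facts about H\"older functions $f$ on $U$, see~\cite{BR,FH}.
\begin{itemize}
\item[(E1)] If $-f$ has pressure zero, then $h(\nu)\leqslant\int f\,d\hat\nu$. Equality holds exactly when $\hat\nu$ is a multiple of the equilibrium state of $-f$.
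\item[(E2)] Two H\"older functions with the same pressure and the same equilibrium state have the same integral over every closed orbit.
\item[(E3)] Suppose that for each small $\varepsilon>0$ we have
$$
\nu\bigl(I_\varepsilon(\phi_Tv)\times J_\varepsilon(v)\bigr)\asymp\exp\left(-\int_0^Tf(\phi_tv)\,dt\right),
$$
with constants independent of $v\in\T$ and $T\geqslant0$. Then $-f$ has pressure zero and $\hat\nu$ is a multiple of its equilibrium state.
\end{itemize}
The hypothesis of (E3) is the Gibbs property of $\hat\nu$. Indeed, the flow box of length $\varepsilon$ near $v$ over $I_\varepsilon(\phi_Tv)\times J_\varepsilon(v)$ is comparable to the Bowen ball of radius $\varepsilon$ and length $T$ around $v$.

\subsection{Hitchin representations}

From now on $\rho$ is a Hitchin representation and $n\geqslant3$. We write $G=\mathrm{PGL}(n,\R)$ and represent its elements by matrices of determinant $\pm1$. By~\cite{Lab1}, $\rho$ is discrete and faithful, and there is an equivariant H\"older map $\xi=(\xi^1,\dots,\xi^{n-1})$ from $\partial\Gamma$ to the flag manifold of $\R^n$. It sends the attracting fixed point $\gamma^+$ of $\gamma$ to the attracting flag of $\rho(\gamma)$, and
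\begin{equation}\label{eq:generic}
\xi^a(x)\oplus\xi^b(y)\oplus\xi^c(z)=\R^n
\end{equation}
whenever $x,y,z$ are distinct and $a+b+c=n$. The map $\xi$ depends continuously on $\rho$~\cite{GW}.

Let $F$ and $\check F$ be the flags with $F^k=\langle e_1,\dots,e_k\rangle$ and $\check F^k=\langle e_{n-k+1},\dots,e_n\rangle$. By~\eqref{eq:generic}, for each $v=(x,y,z)\in\T$ there is a unique $\sigma(v)\in G$ with
$$
\sigma(v)F=\xi(x),\qquad\sigma(v)\check F=\xi(y),\qquad\sigma(v)\langle e_1+\dots+e_n\rangle=\xi^1(z).
$$
We call $\sigma$ the \textit{Frenet frame}. It satisfies $\sigma(\gamma v)=\rho(\gamma)\sigma(v)$. For $x'\neq y$ and $y'\neq x$ we may write
\begin{equation}\label{eq:charts}
\xi(x')=\sigma(v)\,u_v(x')F,\qquad\xi(y')=\sigma(v)\,\check u_v(y')\check F,
\end{equation}
with $u_v(x')$ lower unitriangular and $\check u_v(y')$ upper unitriangular. A unitriangular matrix is \textit{totally positive} if all its minors are positive, except those which vanish because of its triangular shape. We need two further results.
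\begin{itemize}
\item[(H1)] (Fock and Goncharov~\cite{FG}.) The curve $\xi$ is positive. That is, after conjugation by a fixed diagonal matrix of signs, $u_v(x')^{-1}u_v(x'')$ is totally positive for all $x'<x''$ in the interval $\partial\Gamma\setminus\{y\}$. The same holds for $\check u_v$ on $\partial\Gamma\setminus\{x\}$.
\item[(H2)] (Potrie and Sambarino~\cite{PS}.) The number of conjugacy classes with $\alpha_k(\gamma)\leqslant T$ has exponential growth rate $1$. The corresponding rate for $L_1$ equals $1/(n-1)$ only if $\rho$ is Fuchsian.
\end{itemize}
Since $L_1=\alpha_1+\dots+\alpha_{n-1}$, it follows from (H2) that
\begin{equation}\label{eq:rigid}
\alpha_1(\gamma)=\dots=\alpha_{n-1}(\gamma)\ \text{ for all }\gamma\neq1\quad\Longrightarrow\quad\rho\text{ is Fuchsian}.
\end{equation}

The flow fixes $x$ and $y$, so $\sigma(\phi_tv)=\sigma(v)D(v,t)$ with $D$ diagonal. The functions $c_j=\log|D_{jj}|$ are additive cocycles over the flow on $U$. Hence $f_j=c_j(\cdot,1)$ is a H\"older function on $U$, and $\int_0^Tf_j(\phi_tv)\,dt-c_j(v,T)$ is bounded. The integral of $f_j$ over the closed orbit of $\gamma$ is $\lambda_j(\gamma)$. For a current $\nu$ we set
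$$
\langle\nu,\lambda_j\rangle=\int_Uf_j\,d\hat\nu,
$$
and we extend this linearly to combinations of the $\lambda_j$, such as $\alpha_k$ and $L_k$.

\section{The Frenet frame}

The frame $\sigma$ is in general only H\"older on the smooth manifold $\T$. We now change the structure of $\T$ so that $\sigma$ can be differentiated, and we recover the Liouville currents from its derivative.

\subsection{A Lipschitz structure}

For fixed $v$ consider the entries
$$
s_k^v=(u_v)_{k+1,k},\qquad t_k^v=(\check u_v)_{k,k+1},\qquad1\leqslant k\leqslant n-1.
$$
Let $E_{jl}$ denote the elementary matrices. Equip $\partial\Gamma$ with the distance obtained by pulling back, via $\xi$, a Riemannian distance on the flag manifold. The first lemma is a well-known consequence of positivity.

\begin{Lemma}\label{lem:lip}
The functions $s_k^v$ and $t_k^v$ are continuous and strictly monotone. The space $\partial\Gamma$ is locally bi-Lipschitz to an interval. In such a parameter, at every point where $\xi$ is differentiable,
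$$
u_v^{-1}du_v=\sum_kE_{k+1,k}\,ds_k^v,\qquad\check u_v^{-1}d\check u_v=\sum_kE_{k,k+1}\,dt_k^v.
$$
\end{Lemma}

\begin{proof}
Conjugate as in (H1) and put $w=u_v(x')^{-1}u_v(x'')$ for $x'<x''$. Then $w_{k+1,k}=s_k^v(x'')-s_k^v(x')$ is positive. For $j<k<l$, the minor of $w$ with rows $k,l$ and columns $j,k$ gives $w_{lj}\leqslant w_{lk}w_{kj}$. Therefore, with $s=\sum_ks_k^v$,
$$
0<w_{lj}\leqslant\bigl(s(x'')-s(x')\bigr)^{l-j}\qquad(l>j).
$$
It follows that $s$ is a locally bi-Lipschitz parameter and that the entries of $w$ below the subdiagonal vanish to second order. The argument for $\check u_v$ is the same.
\end{proof}

The group $\Gamma$ acts on $\partial\Gamma$ through diffeomorphisms of the flag manifold, hence by bi-Lipschitz maps. Thus $U=\Gamma\backslash\T$ becomes a closed Lipschitz $3$-manifold. In what follows $x,y,z$ also denote positively oriented Lipschitz parameters, and we orient $U$ by $dz\wedge dy\wedge dx$. This orientation does not depend on $\rho$.

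As $\sigma$ is a smooth function of three flags, it is locally Lipschitz. So
$$
A=\sigma^{-1}d\sigma
$$
is an $\mathfrak{sl}(n,\R)$-valued $1$-form on $U$ with bounded measurable coefficients. We write
$$
a_j=A_{jj},\qquad p_k=A_{k+1,k},\qquad q_k=A_{k,k+1}.
$$
Along the orbits of the flow $a_j$ is the differential of $c_j$.

\begin{Lemma}\label{lem:tridiagonal}
The matrix $A$ is tridiagonal. Moreover, for fixed $v=(x,y,z)$ and variable $v'=(x',y',z')$ with $x'\neq y$ and $y'\neq x$, we have
$$
p_k=P_k(v,v')\,ds_k^v(x'),\qquad q_k=Q_k(v,v')\,dt_k^v(y').
$$
Here $P_k$ and $Q_k$ are continuous, nowhere zero, invariant under the diagonal action of $\Gamma$, and equal to $1$ when $v'=v$.
\end{Lemma}

\begin{proof}
Both $\sigma(v')$ and $\sigma(v)u_v(x')$ send $F$ to $\xi(x')$. Hence $\sigma(v')=\sigma(v)u_v(x')B$, where $B=B(v,v')$ is upper triangular, continuous, $\Gamma$-invariant and locally Lipschitz in $v'$. This gives
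$$
A=B^{-1}(u_v^{-1}du_v)B+B^{-1}dB.
$$
The last term is upper triangular. The only non-zero entry of $B^{-1}E_{k+1,k}B$ below the diagonal is $B_{kk}/B_{k+1,k+1}$, in position $(k+1,k)$. Lemma~\ref{lem:lip} now gives the claims about the part of $A$ below the diagonal. For the part above it, use $\check u_v$ and $\check F$ instead.
\end{proof}

\subsection{The Liouville currents}

Choose local Lipschitz lifts $\hat\xi^k$ of $\xi^k$ to $\Lambda^k\R^n$ and set
$$
\tau_k(x,y)=\hat\xi^k(x)\wedge\hat\xi^{n-k}(y)\in\Lambda^n\R^n\simeq\R,\qquad\mu_k=\tfrac12\,\partial_x\partial_y\log|\tau_k|\;dx\,dy.
$$
The signed measure $\mu_k$ does not depend on the lifts or on the parameters, and it is $\Gamma$-invariant. Its value on a rectangle is half the logarithm of a cross ratio. Up to normalisation and forgetting orientations, these are the currents of~\cite{Lab2,MZ}. We include the short verification of their properties in order to fix the constants.

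\begin{Proposition}\label{prop:currents}
Each $\mu_k$ is a current, and
\begin{equation}\label{eq:pq}
p_k\wedge q_k=\partial_x\partial_y\log|\tau_k|\;dy\wedge dx.
\end{equation}
Moreover, for every current $\nu$,
\begin{equation}\label{eq:intersection}
i(\nu,\mu_k)=\langle\nu,L_k\rangle.
\end{equation}
\end{Proposition}

\begin{proof}
Let $v=(x,y,z)$ be a triple at whose three points $\xi$ is differentiable. With the lifts provided by~\eqref{eq:charts}, $\pm\tau_k(x',y')$ is the leading principal $k\times k$ minor of $\check u_v(y')^{-1}u_v(x')$. At $(x,y)$ this matrix is the identity. By Lemma~\ref{lem:lip}, the first derivatives of the minor vanish there, and its mixed second derivative is
$$
-\sum_{j\leqslant k}\dot s_j\dot t_j+\sum_{j\leqslant k-1}\dot s_j\dot t_j=-\dot s_k\dot t_k,
$$
where $\dot s_j=\partial_xs_j^v$ and $\dot t_j=\partial_yt_j^v$. By Lemma~\ref{lem:tridiagonal} we have $p_k\wedge q_k=\dot s_k\dot t_k\,dx\wedge dy$ at $v$. This proves~\eqref{eq:pq}.

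It follows from~\eqref{eq:pq} and Lemmas~\ref{lem:lip} and~\ref{lem:tridiagonal} that $\mu_k$ has full support and locally constant sign. The space of oriented geodesics is connected, so the sign is constant. To find it, let $\gamma\neq1$ and pick $w$ in the open arc from $\gamma^+$ to $\gamma^-$. Since $\hat\xi^k(\gamma^\pm)$ are eigenvectors of $\rho(\gamma)$, we obtain
$$
2\mu_k\bigl([\gamma^-,\gamma^+]\times[\gamma w,w]\bigr)=\log\left|\frac{\tau_k(\gamma^+,w)\,\tau_k(\gamma^-,\gamma w)}{\tau_k(\gamma^+,\gamma w)\,\tau_k(\gamma^-,w)}\right|=L_k(\gamma)>0.
$$
Thus $\mu_k$ is positive. As $\tau_k(x,y)=\pm\tau_{n-k}(y,x)$ and $L_{n-k}=L_k$, the rectangle with the two factors interchanged has the same measure. Up to a null set, the two rectangles form a fundamental domain for the geodesics crossing the axis of $\gamma$. Hence $i(\gamma,\mu_k)=L_k(\gamma)$, and~\eqref{eq:intersection} follows by density and continuity.
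\end{proof}

\section{The transport equation}

For $v=(x,y,z)$ consider the measures $m_v^k=|ds_k^v|$ on $\partial\Gamma\setminus\{y\}$ and $\check m_v^k=|dt_k^v|$ on $\partial\Gamma\setminus\{x\}$. They depend $\Gamma$-equivariantly on $v$. Along an orbit they change only by a Jacobian factor.

\begin{Lemma}\label{lem:transport}
For all $v$ and $t$,
\begin{equation}\label{eq:transport}
m^k_{\phi_tv}=e^{c_k(v,t)-c_{k+1}(v,t)}\,m_v^k.
\end{equation}
Equivalently, for a fixed compact interval $I\not\ni y$, the function $w=\log m_v^k(I)$ solves the transport equation $dw=a_k-a_{k+1}$ along the orbit from $y$ to $x$.
\end{Lemma}

\begin{proof}
From $\sigma(\phi_tv)=\sigma(v)D$ and~\eqref{eq:charts} we get $u_{\phi_tv}=D^{-1}u_vD$. Now compare the entries in position $(k+1,k)$.
\end{proof}

We use~\eqref{eq:transport} to identify $\mu_k$ as an equilibrium state. For $k=1$ this identification is due to~\cite{BCLS}, and the vanishing of the pressure is equivalent to the first part of (H2).

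\begin{Proposition}\label{prop:entropy}
For all $1\leqslant j,k\leqslant n-1$,
$$
\langle\mu_k,\alpha_j\rangle\geqslant\langle\mu_k,\alpha_k\rangle=h(\mu_k).
$$
Equality holds only if $\alpha_j(\gamma)=\alpha_k(\gamma)$ for all $\gamma\neq1$.
\end{Proposition}

\begin{proof}
Fix a small $\varepsilon>0$. For $(x',y')\in I_\varepsilon(v)\times J_\varepsilon(v)$ take $v'=(x',y',z)$. Modulo $\Gamma$, the pairs $(v,v')$ obtained in this way form a compact set. So~\eqref{eq:pq} and Lemma~\ref{lem:tridiagonal} show that
$$
\mu_k\asymp m_v^k\otimes\check m_v^k\quad\text{on }I_\varepsilon(v)\times J_\varepsilon(v),
$$
uniformly in $v$. The functions $v\mapsto m_v^k(I_\varepsilon(v))$ and $v\mapsto\check m_v^k(J_\varepsilon(v))$ are continuous and positive on the compact space $U$. Using~\eqref{eq:transport}, we obtain for $T\geqslant0$
\begin{align*}
\mu_k\bigl(I_\varepsilon(\phi_Tv)\times J_\varepsilon(v)\bigr)&\asymp m_v^k\bigl(I_\varepsilon(\phi_Tv)\bigr)\\
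&=e^{c_{k+1}(v,T)-c_k(v,T)}\,m^k_{\phi_Tv}\bigl(I_\varepsilon(\phi_Tv)\bigr)\\
&\asymp\exp\left(-\int_0^T(f_k-f_{k+1})(\phi_tv)\,dt\right).
\end{align*}
By (E3), $-(f_k-f_{k+1})$ has pressure zero and $\hat\mu_k$ is a multiple of its equilibrium state. This is true for every $k$, so the claims follow from (E1) and (E2).
\end{proof}

\section{The energy identity}

Let $\theta$ be the Maurer--Cartan form of $G$. The $3$-form $\Theta=\tr(\theta\wedge\theta\wedge\theta)$ is closed and left invariant, so it descends to the manifold $\rho(\Gamma)\backslash G$. The Frenet frame induces a Lipschitz map $\sigma:U\to\rho(\Gamma)\backslash G$, and we consider the number
$$
\mathcal{E}(\rho)=\int_U\sigma^*\Theta=\int_U\tr(A\wedge A\wedge A).
$$
We first compute it, and then show that it does not depend on $\rho$.

\begin{Lemma}\label{lem:compute}
We have $\mathcal{E}(\rho)=-6\sum_k\langle\mu_k,\alpha_k\rangle$.
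\end{Lemma}

\begin{proof}
Since $A$ is tridiagonal, a term $A_{jk}\wedge A_{kl}\wedge A_{lj}$ vanishes unless its indices take exactly two values, and these are adjacent. Hence
\begin{align*}
\tr(A\wedge A\wedge A)&=3\sum_k\bigl(a_k\wedge q_k\wedge p_k+a_{k+1}\wedge p_k\wedge q_k\bigr)\\
&=-3\sum_k(a_k-a_{k+1})\wedge p_k\wedge q_k.
\end{align*}
By~\eqref{eq:pq}, the form $a_j\wedge p_k\wedge q_k$ defines the product of $2\mu_k$ with the signed measure $dc_j$ on the orbits. By Fubini's theorem and the flow invariance of $\hat\mu_k$, its total mass on $U$ is
$$
2\int_Uc_j(\cdot,1)\,d\hat\mu_k=2\langle\mu_k,\lambda_j\rangle.
$$
The claim follows.
\end{proof}

The next lemma is an instance of the rigidity of the Chern--Simons invariants of flat bundles~\cite{CS}.

\begin{Lemma}\label{lem:constant}
The function $\mathcal{E}$ is constant along paths of Hitchin representations.
\end{Lemma}

\begin{proof}
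As $\sigma$ is Lipschitz, $\mathcal{E}(\rho)$ is the value of the cohomology class of $\Theta$ on $\sigma_*[U]$. It therefore depends only on the homotopy class of the continuous map $\sigma$. In particular, we may now return to the smooth structure of $U$.

The space of representations is a real algebraic set, so it is enough to consider a smooth path $\rho_t$, $0\leqslant t\leqslant1$. The Frenet frames $\sigma_t$ form a continuous section of the smooth fibre bundle
$$
\Gamma\backslash\bigl([0,1]\times\T\times G\bigr)\to[0,1]\times U,
$$
where $\gamma$ acts by $(t,v,g)\mapsto(t,\gamma v,\rho_t(\gamma)g)$. Replace this section by a homotopic smooth one $\tilde\sigma_t$. Then $A_t=\tilde\sigma_t^{-1}d\tilde\sigma_t$ is a smooth family of $1$-forms on $U$ with $dA_t=-A_t\wedge A_t$, and $\mathcal{E}(\rho_t)=\int_U\tr(A_t\wedge A_t\wedge A_t)$. Differentiating the flatness condition gives $d\dot A_t=-\dot A_t\wedge A_t-A_t\wedge\dot A_t$. Hence
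$$
\frac{\partial}{\partial t}\tr(A_t\wedge A_t\wedge A_t)=3\tr(\dot A_t\wedge A_t\wedge A_t)=-3\,d\tr(\dot A_t\wedge A_t),
$$
and Stokes' theorem concludes the proof.
\end{proof}

From here on we write $r_k=k(n-k)$, so that $r_1+\dots+r_{n-1}=(n^3-n)/6$. We can now prove~\eqref{eq:sumrule}.

\begin{Proposition}\label{prop:energy}
For every Hitchin representation,
$$
\sum_{k=1}^{n-1}h(\mu_k)=\sum_{k=1}^{n-1}\langle\mu_k,\alpha_k\rangle=\frac{n^3-n}{6}\,\pi^2|\chi(S)|.
$$
\end{Proposition}

\begin{proof}
The first equality is contained in Proposition~\ref{prop:entropy}. By Lemmas~\ref{lem:compute} and~\ref{lem:constant}, it suffices to check the second when $\rho$ is Fuchsian. Let $\ell$ and $\nu_0$ be the length function and the Liouville current of the corresponding hyperbolic metric. Then $\alpha_k=\ell$ and $L_k=r_k\ell$. By density,
\begin{equation}\label{eq:fuchsian}
\langle\nu,\alpha_k\rangle=i(\nu,\nu_0)\quad\text{and}\quad i(\nu,\mu_k)=r_k\,i(\nu,\nu_0)
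\end{equation}
for all currents $\nu$. So $\langle\mu_k,\alpha_k\rangle=r_k\,i(\nu_0,\nu_0)$, and~\eqref{eq:bonahon} gives the result.
\end{proof}

\begin{Remark}
Let $X$ be the geodesic vector field and $\omega_1$ the contact form on the unit tangent bundle of a closed Riemannian surface. For a smooth function $u$ put $\eta=du-(Xu)\omega_1$. Stokes' theorem gives
$$
\int\eta\wedge d\eta=\int(Xu)^2\,\omega_1\wedge d\omega_1.
$$
Expanding the left hand side yields Pestov's identity, whose version for thermostats is used in~\cite{MP}. Since $\tr(A\wedge A\wedge A)=-\tr(A\wedge dA)$, Proposition~\ref{prop:energy} is a matrix analogue of it. In both cases the integrand simplifies because of the structure equations, while the integral is known for topological reasons.
\end{Remark}

\section{The volume rigidity result}

We now combine Propositions~\ref{prop:entropy} and~\ref{prop:energy}. They give a sharp bound for the intersection of the total current with each $\mu_k$ separately.

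\begin{Theorem}\label{thm:main}
Let $\rho:\Gamma\to\PSL(n,\R)$ be a Hitchin representation and $1\leqslant k\leqslant n-1$. Then
$$
i(\mu,\mu_k)\geqslant k(n-k)\,\frac{n^3-n}{6}\,\pi^2|\chi(S)|,
$$
with equality if and only if $\rho$ is Fuchsian.
\end{Theorem}

The first statement of the introduction follows by summing over $k$.

\begin{Corollary}\label{cor:total}
For every $n\geqslant3$ and every Hitchin representation $\rho:\Gamma\to\PSL(n,\R)$,
$$
i(\mu,\mu)\geqslant\left(\frac{n^3-n}{6}\right)^2\pi^2|\chi(S)|,
$$
with equality if and only if $\rho$ is Fuchsian.
\end{Corollary}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $l\leqslant n/2$ we have $\lambda_l-\lambda_{n+1-l}=\alpha_l+\dots+\alpha_{n-l}$. Together with $L_{n-k}=L_k$, this gives
\begin{equation}\label{eq:kappa}
L_k=\sum_{j=1}^{n-1}\kappa_{kj}\alpha_j,\qquad\kappa_{kj}=\min\{k,n-k,j,n-j\}>0,\qquad\sum_j\kappa_{kj}=r_k.
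\end{equation}
By~\eqref{eq:intersection} and Proposition~\ref{prop:entropy},
$$
i(\mu,\mu_k)=\sum_{l,j}\kappa_{kj}\langle\mu_l,\alpha_j\rangle\geqslant r_k\sum_lh(\mu_l).
$$
Proposition~\ref{prop:energy} turns this into the stated inequality. If equality holds, then $\alpha_j(\gamma)=\alpha_l(\gamma)$ for all $j$, $l$ and $\gamma$, so $\rho$ is Fuchsian by~\eqref{eq:rigid}. The converse follows from~\eqref{eq:fuchsian} and~\eqref{eq:bonahon}.
\end{proof}

It remains to treat the current $\mu_1$ on its own.

\begin{Theorem}\label{thm:hilbert}
For $3\leqslant n\leqslant9$ and every Hitchin representation $\rho:\Gamma\to\PSL(n,\R)$,
$$
i(\mu_1,\mu_1)\geqslant(n-1)^2\pi^2|\chi(S)|,
$$
with equality if and only if $\rho$ is Fuchsian.
\end{Theorem}

The difficulty is that Proposition~\ref{prop:energy} involves all the currents. We eliminate $\mu_2,\dots,\mu_{n-2}$ by a summation by parts, which uses the symmetry of $i$.

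\begin{Lemma}\label{lem:telescope}
Let $R_1,\dots,R_n$ be real numbers such that
\begin{itemize}
\item[(i)] $R_{n+1-k}=-R_k$ for all $k$, and $R_k-R_{k+1}\geqslant r_k$ for $1\leqslant k\leqslant n-1$;
\item[(ii)] $(n-2)R_1>(n-1)R_2$;
\item[(iii)] $(n-k-1)R_k\geqslant(n-k+1)R_{k+1}$ for $2\leqslant k\leqslant n/2-1$.
\end{itemize}
Then
$$
i(\mu_1,\mu_1)\geqslant\frac{n^3-n}{12R_1}\,(n-1)^2\pi^2|\chi(S)|,
$$
and equality implies that $\rho$ is Fuchsian.
\end{Lemma}

\begin{proof}
Put $\hat L_k=L_k/r_k$ for $1\leqslant k\leqslant n-1$, and $\hat L_0=\hat L_n=\hat L_1$. By~\eqref{eq:kappa}, each $\hat L_k$ is a convex combination of the simple roots with positive coefficients. Define
$$
\beta_k=R_k\hat L_{k-1}-R_{k+1}\hat L_{k+1},\qquad1\leqslant k\leqslant n-1.
$$
The coefficients of $\beta_k$ in the basis $\alpha_1,\dots,\alpha_{n-1}$ add up to $R_k-R_{k+1}\geqslant r_k$. We claim that they are non-negative, and positive when $k=1$.

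Since $\beta_{n-k}=\beta_k$, we may assume that $k\leqslant n/2$. Then $R_k>0$ by (i). If $k>n/2-1$, then $R_{k+1}\leqslant0$ and the claim is clear. Otherwise $R_{k+1}>0$, and we let $l=\max\{1,k-1\}$. By~\eqref{eq:kappa} we have $\kappa_{k+1,j}\leqslant\frac{k+1}{l}\kappa_{lj}$. So each coefficient of $\hat L_{k+1}$ is at most $(n-l)/(n-k-1)$ times the corresponding coefficient of $\hat L_l=\hat L_{k-1}$. The claim now follows from (ii) and (iii).

As $h(\mu_k)\geqslant0$, the claim and Proposition~\ref{prop:entropy} give
\begin{equation}\label{eq:beta}
\frac{1}{r_k}\langle\mu_k,\beta_k\rangle\geqslant h(\mu_k).
\end{equation}
On the other hand,~\eqref{eq:intersection} shows that for $1\leqslant k\leqslant n-2$
$$
\frac{1}{r_k}\langle\mu_k,\hat L_{k+1}\rangle=\frac{i(\mu_k,\mu_{k+1})}{r_kr_{k+1}}=\frac{1}{r_{k+1}}\langle\mu_{k+1},\hat L_k\rangle.
$$
It also shows that $\langle\mu_{n-1},L_1\rangle=\langle\mu_1,L_{n-1}\rangle=i(\mu_1,\mu_1)$. Hence the sum of the left hand sides of~\eqref{eq:beta} telescopes, and we obtain
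$$
\frac{2R_1}{(n-1)^2}\,i(\mu_1,\mu_1)\geqslant\sum_kh(\mu_k).
$$
Proposition~\ref{prop:energy} gives the stated inequality. If equality holds, then it holds in~\eqref{eq:beta} for $k=1$. The coefficients of $\beta_1$ are positive, so $\langle\mu_1,\alpha_j\rangle=h(\mu_1)$ for every $j$. By Proposition~\ref{prop:entropy} and~\eqref{eq:rigid}, $\rho$ is Fuchsian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
We apply Lemma~\ref{lem:telescope} with $R_k=T_k$, where
\begin{equation}\label{eq:T}
T_k=\sum_{j=k}^{n-1}r_j-\frac{n^3-n}{12},\qquad1\leqslant k\leqslant n.
\end{equation}
Condition (i) holds with $T_k-T_{k+1}=r_k$, and $T_1=(n^3-n)/12$. Condition (ii) reads $T_1<(n-1)^2$, that is,
$$
n(n+1)<12(n-1).
$$
This is true for $3\leqslant n\leqslant9$. Condition (iii) reads $2T_k\leqslant(n-k+1)r_k$. For $k=2$ it is equivalent to $T_1\leqslant(n-1)^2$, which we have just checked. The only other cases are $k=3$ with $n=8$ or $n=9$, where it reads $46\leqslant90$ and $76\leqslant126$. The lemma now gives the inequality and shows that equality forces $\rho$ to be Fuchsian. The converse again follows from~\eqref{eq:fuchsian} and~\eqref{eq:bonahon}.
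\end{proof}

\appendix

\section{The Liouville volume in higher dimensions}\label{app}

For $n\geqslant10$ the sequence~\eqref{eq:T} violates condition (ii) of Lemma~\ref{lem:telescope}. Enlarging its first terms gives a bound which is uniform in $n$, though not sharp.

\begin{Proposition}
For $n\geqslant10$ and every Hitchin representation $\rho:\Gamma\to\PSL(n,\R)$,
$$
i(\mu_1,\mu_1)>\tfrac45\,(n-1)^2\pi^2|\chi(S)|.
$$
\end{Proposition}

\begin{proof}
Put $N_k=(n-k)(n-k+1)$ and $b_k=T_k/N_k$ for $1\leqslant k\leqslant n-1$. From $T_{k+1}=T_k-r_k$ we find, for $k\leqslant n-2$,
$$
b_{k+1}\leqslant b_k\iff(n-k+1)T_{k+1}\leqslant(n-k-1)T_k\iff2b_k\leqslant k.
$$
Let $m$ be the smallest $k$ with $2b_k\leqslant k$. Since $T_k\leqslant r_k$ for $k=\lfloor n/2\rfloor$, we have $m\leqslant n/2$. By induction $b_k$ is non-increasing for $k\geqslant m$, while $k<2b_k<2b_m$ for $k<m$. Define
$$
R_k=b_mN_k\quad(k\leqslant m),\qquad R_k=T_k\quad(m\leqslant k\leqslant n+1-m),
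$$
and $R_k=-R_{n+1-k}$ for the remaining $k$. For $k<m$ we have $R_k-R_{k+1}=2b_m(n-k)>r_k$, so (i) holds. The inequality in (iii) holds for $1\leqslant k\leqslant n/2-1$: it is an equality for $k<m$, and it follows from $b_{k+1}\leqslant b_k$ for $k\geqslant m$. Its case $k=1$ implies (ii), because $R_2>0$. As $R_1=b_mn(n-1)$, Lemma~\ref{lem:telescope} gives
$$
i(\mu_1,\mu_1)\geqslant\frac{n+1}{12b_m}\,(n-1)^2\pi^2|\chi(S)|.
$$

It remains to show that $b_m<5(n+1)/48$. Put $w=n-m+\frac12$. Evaluating the sum in~\eqref{eq:T}, and then using $N_m<w^2$ and the inequality of arithmetic and geometric means, we get
$$
b_m=\frac n2-\frac w3-\frac{n^3-n}{12N_m}<\frac n2-\left(\frac w6+\frac w6+\frac{n^3-n}{12w^2}\right)\leqslant\frac n2-\frac12\left(\frac{n^3-n}{2}\right)^{1/3}.
$$
Finally, $n^3-n\geqslant(n-\frac14)^3$ and $(19/24)^3<1/2$. Hence
$$
b_m<\frac n2-\frac{19}{48}\left(n-\frac14\right)<\frac{5(n+1)}{48}.\qedhere
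$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC}
\textsc{I.~Adeboye} and \textsc{D.~Cooper}, The area of convex projective surfaces and Fock--Goncharov coordinates. arXiv:1506.08245.

\bibitem{Bon}
\textsc{F.~Bonahon}, The geometry of Teichm\"uller space via geodesic currents, \emph{Invent. Math.} \textbf{92} (1988), 139--162.

\bibitem{BR}
\textsc{R.~Bowen} and \textsc{D.~Ruelle}, The ergodic theory of Axiom A flows, \emph{Invent. Math.} \textbf{29} (1975), 181--202.

\bibitem{BCLS}
\textsc{M.~Bridgeman}, \textsc{R.~Canary}, \textsc{F.~Labourie}, and \textsc{A.~Sambarino}, Simple root flows for Hitchin representations, \emph{Geom. Dedicata} \textbf{192} (2018), 57--86.

\bibitem{CS}
\textsc{S.-S.~Chern} and \textsc{J.~Simons}, Characteristic forms and geometric invariants, \emph{Ann. of Math. (2)} \textbf{99} (1974), 48--69.

\bibitem{CTT}
\textsc{B.~Collier}, \textsc{N.~Tholozan}, and \textsc{J.~Toulisse}, The geometry of maximal representations of surface groups into $\mathrm{SO}_0(2,n)$, \emph{Duke Math. J.} \textbf{168} (2019), 2873--2949.

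\bibitem{FH}
\textsc{T.~Fisher} and \textsc{B.~Hasselblatt}, \emph{Hyperbolic flows}, Zurich Lectures in Advanced Mathematics, European Mathematical Society, 2019.

\bibitem{FM}
\textsc{X.~Flamm} and \textsc{G.~Martone}, Holmes--Thompson area of inscribed polygons and convex projective structures, 2026. arXiv:2601.04009.

\bibitem{FG}
\textsc{V.~Fock} and \textsc{A.~Goncharov}, Moduli spaces of local systems and higher Teichm\"uller theory, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{103} (2006), 1--211.

\bibitem{GW}
\textsc{O.~Guichard} and \textsc{A.~Wienhard}, Anosov representations: domains of discontinuity and applications, \emph{Invent. Math.} \textbf{190} (2012), 357--438.

\bibitem{Hit}
\textsc{N.~Hitchin}, Lie groups and Teichm\"uller space, \emph{Topology} \textbf{31} (1992), 449--473.

\bibitem{Lab1}
\textsc{F.~Labourie}, Anosov flows, surface groups and curves in projective space, \emph{Invent. Math.} \textbf{165} (2006), 51--114.

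\bibitem{Lab2}
\textsc{F.~Labourie}, Cross ratios, surface groups, $\PSL(n,\R)$ and diffeomorphisms of the circle, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{106} (2007), 139--213.

\bibitem{LZ}
\textsc{G.-S.~Lee} and \textsc{T.~Zhang}, Collar lemma for Hitchin representations, \emph{Geom. Topol.} \textbf{21} (2017), 2243--2280.

\bibitem{MZ}
\textsc{G.~Martone} and \textsc{T.~Zhang}, Positively ratioed representations, \emph{Comment. Math. Helv.} \textbf{94} (2019), 273--345.

\bibitem{MP}
\textsc{T.~Mettler} and \textsc{G.~P.~Paternain}, Convex projective surfaces with compatible Weyl connection are hyperbolic, \emph{Anal. PDE} \textbf{13} (2020), 1073--1097.

\bibitem{PS}
\textsc{R.~Potrie} and \textsc{A.~Sambarino}, Eigenvalues and entropy of a Hitchin representation, \emph{Invent. Math.} \textbf{209} (2017), 885--925.

\bibitem{Sig}
\textsc{K.~Sigmund}, On the space of invariant measures for hyperbolic flows, \emph{Amer. J. Math.} \textbf{94} (1972), 31--37.

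\bibitem{Tho}
\textsc{N.~Tholozan}, Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\PSL(3,\R)$, \emph{Duke Math. J.} \textbf{166} (2017), 1377--1403.

\end{thebibliography}

\end{document}
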